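\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{dsfont}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathds{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dk}{\,\frac{\mathrm{d}k}{(2\pi)^3}}
\newcommand{\add}{a_{\mathrm{dd}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}

\title{The exact stability threshold and the self-bound liquid of a dipolar Bose gas with fixed interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider bosons in $\R^3$ whose pair potential is the sum of a contact and a dipole-dipole interaction, smeared over a large but fixed multiple of the scattering length $a$. We prove that the $N$-body Hamiltonian is non-negative for every $N$ if and only if $a$ is at least the dipolar length $\add$. When $a$ is slightly smaller than $\add$, the particles form a self-bound liquid stabilized by quantum fluctuations. We determine its binding energy and its density, with their universal constants, as $a\uparrow\add$. We also obtain the dipolar Lee-Huang-Yang formula in the whole stable range, threshold included. The potential is not scaled with the particle number or the density, and its strength does not tend to zero.
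\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In Bose-Einstein condensates of strongly magnetic atoms, the usual contact repulsion competes with the dipole-dipole interaction
\[
K(x)=\frac{1-3\cos^2\theta}{|x|^3},\qquad \cos\theta=\frac{x_3}{|x|}.
\]
The two forces are measured by the scattering length $a$ and the dipolar length $\add$. Gross-Pitaevskii (GP) theory predicts that the gas is stable for $a\geq\add$ and collapses otherwise. In 2016, experiments showed that the collapse can stop, leaving a very dilute liquid which holds together without a trap \cite{Chomaz-16,Schmitt-16}. We refer to \cite{Review} for a survey.

The accepted explanation \cite{WacSan-16,Baillie-16} follows an idea of Petrov for mixtures \cite{Petrov-15}. The mean-field energy density of an elongated sample is $4\pi(a-\add)\rho^2$. Near the threshold it can be balanced by the Lee-Huang-Yang (LHY) correction \cite{LHY-57}, of order $\rho^{5/2}$, whose dipolar version was computed in \cite{Schutzhold-06,LimPel-11}; see also \cite{Cherny-19}. This argument applies Bogoliubov's theory to a state that the same theory declares unstable, and it does not exclude denser states of lower energy.

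The rigorous many-body theory of dipolar gases was initiated by Triay, who derived the GP energy \cite{Tri-18} and the time-dependent GP equation \cite{Tri-19} for potentials $N^{3\beta-1}w(N^\beta x)$, with $\beta<3/8$ at best. In both works the range of $\beta$ is limited by the available lower bounds on the Hamiltonian. Droplets have been constructed as minimizers of the GP functional with an added LHY term \cite{Tri-19b,LuoSty-21}, this functional being taken as the model.

For repulsive short-range potentials, the leading order of the energy is due to Dyson \cite{Dyson-57} and Lieb and Yngvason \cite{LieYng-98}. It was extended to some potentials with a shallow attractive part in \cite{Yin-10}. The LHY term was obtained in \cite{GiuSei-09,BriSol-20} for potentials that become weaker as the gas becomes more dilute. For a fixed potential, the upper bound is proved in \cite{YauYin-09,BasCenSch-21,BBCOS-26,BBCOS-26b} and the lower bound is due to Fournais and Solovej \cite{FouSol-20,FouSol-23}. See \cite{Olivieri-25} for repulsive mixtures and \cite{ReiTri-26} for the role of the assumptions on symmetry and range. The lower bounds of Fournais and Solovej rely on the positivity of the potential, and on a leading term that penalizes high densities. At the dipolar threshold neither is available.

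Here we treat the threshold, and both sides of it, for a fixed interaction. We show that many-body binding sets in \emph{exactly} at $a=\add$, where $a$ is the full scattering length of the two-body problem. We compute the energy and the density of the liquid that appears there, and we prove the equation of state of \cite{Schutzhold-06,LimPel-11} for all $0\leq\add\leq a$. Our restriction is on the short-distance form of the potential, which is the pseudopotential of \cite{YiYou-00} smeared over a length $R$, with $R/a$ larger than a fixed constant. This ratio stays bounded in all our limits, so every order of the Born series for $a$ matters more than the LHY term.

The lower bound uses neither condensation nor second quantization. It is a Hardy inequality, obtained from a vector field on $\R^{3N}$. As in \cite{Dyson-57}, each particle is studied in the field of the others. We first freeze the density at all scales, which defines a local length at every point. Below that length, the vector field is a sum over self-avoiding chains of particles, with coefficients chosen so that the large many-body terms cancel. Its first correction resembles the backflow of Feynman and Cohen \cite{FeyCoh-56}. Above that length, either the density is almost constant and we recover Bogoliubov's energy, or it varies and the kinetic energy pays for all errors. The upper bound uses a Jastrow state \cite{Jastrow-55}, whose pair correlation we compute from the identity of Georgii, Nguyen and Zessin \cite{NguZes-79} and a monotonicity argument.

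\section{Setting and main result}

\subsection{The effective energy}

We take $\hbar=2m=1$ and $\widehat f(k)=\int f(x)e^{-ik\cdot x}\dd x$. Fix a radial function $0\leq\phi\in C_c^\infty(B(0,1/2))$ of integral one, and set $\phi_R=R^{-3}\phi(\cdot/R)$ and $\eta_R=\phi_R*\phi_R$. For $b,\add\geq0$, not both zero, the interaction is
\begin{equation}\label{eq:v}
v=8\pi(b+\add)\,\eta_R+6\add\,K*\eta_R,\qquad
\widehat v(k)=8\pi\Big(b+3\add\frac{k_3^2}{|k|^2}\Big)\widehat\phi(Rk)^2 .
\end{equation}
It is smooth and equals $6\add K$ for $|x|>R$. We assume throughout that
\begin{equation}\label{eq:R0}
R\geq R_0\max(b,\add),
\end{equation}
where $R_0$ is a large constant depending only on $\phi$. In all estimates the unit of length is chosen so that $\max(b,\add)=1$. The constants $C,c>0$, and those implicit in $\lesssim$ and $\sim$, depend only on $\phi$ unless we say otherwise, and $R_0$ is chosen last. We write $\jb{x}=R+|x|$ and $\sigma_\pm=\max(\pm\sigma,0)$.

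\begin{prop}\label{prop:scatt}
There is a smooth even function $u$, with $|\nabla^mu|\lesssim\jb{x}^{-1-m}$ for $m\leq3$, such that $f=e^{-u}$ solves $-\Delta f+\frac12vf=0$, that is,
\begin{equation}\label{eq:scatt}
\tfrac12v=-\Delta u+|\nabla u|^2 .
\end{equation}
The number $\sigma=b-\frac1{4\pi}\int|\nabla u|^2$ is continuous and strictly increasing in $b$, and $b-\sigma\sim R^{-1}$. Let
\[
U(x)=\frac{\sigma_++\frac32\add\sin^2\theta}{|x|},\qquad u^+=\eta_R*U,\qquad u^\flat=u-u^+ .
\]
Then $\widehat U(k)=4\pi(\sigma_+|k|^2+3\add k_3^2)|k|^{-4}$ and
\begin{equation}\label{eq:uflat}
|\nabla^mu^\flat|\lesssim\big(\jb{x}^{-1}+\sigma_-\big)\jb{x}^{-1-m}\quad(m\leq3),\qquad u\geq-C\sigma_-^2 .
\end{equation}
\end{prop}

\begin{rem}
The spherical average of $f$ is $1-a/|x|+O(|x|^{-2})$ with
\[
a:=\add+\sigma ,
\]
so $a$ is the scattering length of $v$. For given $\add>0$ and $R$, there is a unique $b_c\in(0,\add)$ at which $a=\add$.
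\end{rem}

\begin{proof}[Proof of Proposition \ref{prop:scatt}]
Let $\mathcal Nh=h*(4\pi|x|)^{-1}$, and suppose that $|\nabla^mh|\leq\jb{x}^{-4-m}$ for $m\leq2$. Rescale to $R=1$ and split the convolution smoothly into the regions $|y|<|x|/2$, $|x-y|<|x|/2$ and the rest. This gives $|\nabla^m\mathcal Nh|\lesssim R^{-1}\jb{x}^{-1-m}$ for $m\leq3$. If $h$ is even with zero integral, a second order Taylor expansion of the kernel in the first region improves the bound to $\jb{x}^{-2-m}$. If $h$ is even with zero integral and $|h|\leq R\jb{x}^{-5}$, the same expansion gives $|\mathcal Nh|\lesssim R^{1/2}\jb{x}^{-5/2}$.

Equation \eqref{eq:scatt} reads
\[
u=\eta_R*\frac{b+\frac32\add\sin^2\theta}{|x|}-\mathcal N|\nabla u|^2 .
\]
On bounded sets for the norm $\max_{m\leq3}\sup\jb{x}^{1+m}|\nabla^mu|$, the right side is a contraction with constant $O(R^{-1})$. This gives $u$, with $\int|\nabla u|^2\sim R^{-1}$. The last integral is Lipschitz in $b$ with constant $O(R^{-1})$, which proves the claims on $\sigma$.

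Let $P_l=P_l(\cos\theta)$ be the Legendre polynomials, $U_0=(a-\add P_2)/|x|$ and $u^0=u-\eta_R*U_0$. The function $-\Delta u^0=4\pi(b-\sigma)\eta_R-|\nabla u|^2$ is even with zero integral, so $|\nabla^mu^0|\lesssim\jb{x}^{-2-m}$. Since $u^\flat=u^0-\sigma_-\eta_R*|x|^{-1}$, the first bound in \eqref{eq:uflat} follows. Next,
\[
|x|^4|\nabla U_0|^2=a^2+\tfrac75\add^2+\big(\tfrac87\add^2-2a\add\big)P_2-\tfrac{54}{35}\add^2P_4 .
\]
Hence $|\nabla U_0|^2=\Delta V$ away from the origin, where
\[
|x|^2V=\tfrac12a^2+\tfrac7{10}\add^2+\big(\tfrac12a\add-\tfrac27\add^2\big)P_2+\tfrac3{35}\add^2P_4\geq\tfrac14(a^2+\add^2).
\]
Cut $V$ off smoothly in $|x|\leq2R$. Then $\Delta(u^0-V)$ is even, has zero integral and is $O(R\jb{x}^{-5})$. Therefore $u^0\gtrsim|x|^{-2}$ for $|x|\geq CR$. For $|x|\leq CR$ we have $u^+\gtrsim R^{-1}\gg|u^0|$. As $u^+\geq0$, we get $u\geq c\jb{x}^{-2}-C\sigma_-\jb{x}^{-1}\geq-C\sigma_-^2$.
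\end{proof}

The predicted energy density is
\begin{equation}\label{eq:A}
\mathcal E(\rho)=4\pi\sigma\rho^2+A\rho^{5/2},\qquad A=\frac{512\sqrt\pi}{15}\int_0^1\big(\sigma_++3\add t^2\big)^{5/2}\dd t .
\end{equation}
We will meet $A$ in another form. Let $g(t)=2/(1+\sqrt{1+4t})$, so that $g+tg^2=1$ and $|g'|\leq1$. Since $\int_0^\infty(1-g(k^{-2})^2)\dd k=32/15$,
\begin{equation}\label{eq:A2}
A=\int|k|^2\,\widehat U^2\big(1-g(\widehat U)^2\big)\dk .
\end{equation}
For $\sigma<0$ we have $A=\frac{256}5\sqrt{3\pi}\,\add^{5/2}$, and $\mathcal E(\rho)/\rho$ attains its minimum $e_*$ only at $\rho_*$, where
\begin{equation}\label{eq:star}
\rho_*=\frac{25\pi}{27648}\,\frac{(\add-a)^2}{\add^5},\qquad e_*=-\frac{25\pi^2}{20736}\,\frac{(\add-a)^3}{\add^5}.
\end{equation}

\subsection{Main result: the threshold and the liquid}

The Hamiltonian is
\[
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}v(x_i-x_j),
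\]
acting on symmetric functions. Let $E(N)$ be the bottom of its spectrum in the whole space, without a trap. Since $\widehat v\geq0$ we have $E(N)\geq-Nv(0)/2$, and since $v$ vanishes at infinity $E$ is subadditive. We can thus define
\[
e_\infty=\lim_{N\to\infty}\frac{E(N)}N=\inf_N\frac{E(N)}N\in(-\infty,0].
\]
The energy of a confined dipolar gas depends on the shape of the container. We use containers elongated along the dipoles, $\Omega_{N,L}=(0,L)^2\times(0,N/(\rho L^2))$. With $E(N,\Omega)$ the Dirichlet ground state energy, we set
\[
e^+(\rho)=\limsup_{L\to\infty}\limsup_{N\to\infty}\frac{E(N,\Omega_{N,L})}{|\Omega_{N,L}|},
\]
and we define $e^-(\rho)$ with two lower limits. Finally, given a reference density $\rho$, we tile $\R^3$ by cubes of side $(\rho\max(b,\add))^{-1/2}$, the order of the healing length. We denote by $\rho_j$ the number of particles per unit volume in the cube containing $x_j$.

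\begin{theo}[Main Theorem]\label{theo:main}
There is $R_0$, depending only on $\phi$, such that the following holds under \eqref{eq:R0}.
\begin{enumerate}
\item $H_N\geq0$ for every $N$ if and only if $a\geq\add$.
\item Fix $\add>0$ and $R$, and let $b\uparrow b_c$, so that $a\uparrow\add$. Then
\[
e_\infty=-\frac{25\pi^2}{20736}\,\frac{(\add-a)^3}{\add^5}\,\big(1+o(1)\big).
\]
Moreover, take $\rho_*$ from \eqref{eq:star} as reference density. For every $\eps>0$ there is $\eps'>0$ such that, for $b$ close enough to $b_c$, every $N$ and every normalized $\Psi$ with $\jb{\Psi,H_N\Psi}\leq(1-\eps')Ne_\infty$,
\[
\big\langle\Psi,\#\{j:|\rho_j-\rho_*|>\eps\rho_*\}\,\Psi\big\rangle\leq\eps N .
\]
\item Fix $v$ with $a\geq\add$. Then, as $\rho\to0$,
\[
e^\pm(\rho)=4\pi(a-\add)\rho^2+\frac{512\sqrt\pi}{15}\rho^{5/2}\int_0^1\big(a-\add+3\add t^2\big)^{5/2}\dd t+o(\rho^{5/2}).
\]
\end{enumerate}
\end{theo}

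\begin{rem}
The Hamiltonian with potential $N^{3\beta-1}v(N^\beta x)$, as in \cite{Tri-18,Tri-19}, is unitarily equivalent to $N^2H_N$ with $R$ replaced by $RN^{1-\beta}$. In the GP regime $\beta=1$ it is therefore stable of the second kind if and only if $a\geq\add$. In particular, the condition $\widehat v\geq0$ is not sufficient.
\end{rem}

\begin{rem}
The hypothesis on $\Psi$ in (2) is preserved by the Schr\"odinger flow. Such a state keeps the density $\rho_*$ for all times, although nothing confines it. We do not prove condensation in the liquid, and hard cores are not covered. Our value of $R_0$ is very large.
\end{rem}

\section{The vector field method}

\subsection{Presentation of the method}

Theorem \ref{theo:main} will follow from two bounds.

\begin{prop}[Lower bound]\label{prop:lower}
If $\sigma\geq0$, then $H_N\geq0$ for all $N$. Next, let $M\geq1$ and $\eps>0$. Suppose that the reference density $\rho$ is small enough, depending on $M,\eps,R,\phi$, and that $\sigma_-\leq M\sqrt\rho$. Then for all $N$ and all bounded open sets $\Omega$, as forms on $C_c^\infty(\Omega^N)$,
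\begin{equation}\label{eq:lower}
H_N\geq4\pi\sigma_+\frac{N^2}{|\Omega'|}+\sum_{j=1}^N\min\big\{A\rho_j^{3/2}-4\pi\sigma_-\rho_j,\ M\rho^{3/2}\big\}-\eps\rho^{3/2}N,
\end{equation}
where $\Omega'$ is the $\rho^{-1}$-neighborhood of $\Omega$.
\end{prop}

\begin{prop}[Upper bound]\label{prop:upper}
Fix $\add$ and $R$ and let $\rho\to0$. Assume either that $b$ is fixed with $\sigma\geq0$, or that $0<-\sigma=O(\sqrt\rho)$. Then $e^+(\rho)\leq\mathcal E(\rho)+o(\rho^{5/2})$.
\end{prop}

For a real Lipschitz vector field $F=(F_1,\dots,F_N)$ on $\R^{3N}$, integration by parts gives
\begin{equation}\label{eq:hardy}
\|\nabla\Psi\|^2=\mathcal D+\Big\langle\sum_i\big(\Div_{x_i}F_i-|F_i|^2\big)\Big\rangle_\Psi,\qquad
\mathcal D=\sum_i\|(\nabla_{x_i}+F_i)\Psi\|^2,
\end{equation}
where $\jb{G}_\Psi=\int G|\Psi|^2$. By \eqref{eq:scatt}, the choice $F_i=\sum_{k\neq i}\nabla u(x_i-x_k)$ cancels the potential. It also creates a three-body term which is far too large. We therefore cut $u$ off slightly below the local healing length, cancel the three-body term by adding chains, and treat the larger scales with a separate field $Z$.

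Until the end of Section \ref{sec:estimate} we fix
\[
\alpha=10^{-5},\qquad\gamma=10^{-3},\qquad p_0=4\alpha^{-2},
\]
and a length $r_\infty\geq R^3$ such that $\sigma_-\leq r_\infty^{-0.95}$. In particular $b-\sigma_+\gtrsim R^{-1}$. We write $\mu=\sum_j\delta_{x_j}$.

\subsection{Freezing the density}

A \emph{site} is a pair $q=(s,y)$ with $s\in2^{\mathbb Z}R$ and $y\in s\mathbb Z^3$. Let
\[
\chi_q(x)=\prod_{l=1}^3\Big(1-\frac{|(x-y)\cdot e_l|}s\Big)_+,\qquad n_q=\int\chi_q\dd\mu .
\]
At each scale $s$ the $\chi_q$ form a partition of unity, and $\int\chi_q=s^3$. Each $\chi_q$ is a non-negative combination of those at any smaller scale. Thus $n_q/s^3$ is an average of the corresponding densities at a smaller scale, a property we call \emph{refinement}.

Let $\Psi\in C_c^\infty(\Omega^N)$. Consider the finitely many sites with $R^{0.95}\leq s\leq r_\infty$ whose support meets $\Omega$, and put $f_q=\max(s^{-0.45}\sqrt{n_q},1)$. With $\Theta(t)=\cos(\pi t/2)\one_{|t|\leq1}$ and integers $\mathbf m=(m_q)$, let $\Psi_{\mathbf m}=\Psi\prod_q\Theta(f_q-m_q)$. Then $\sum_{\mathbf m}|\Psi_{\mathbf m}|^2=|\Psi|^2$. We have $|\nabla_{x_j}f_q|^2\lesssim s^{-3.8}$, and this gradient vanishes unless $n_q\geq s^{0.9}$ and $x_j\in\operatorname{supp}\chi_q$. The IMS formula gives
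\begin{equation}\label{eq:IMS}
\jb{\Psi,H_N\Psi}\geq\sum_{\mathbf m}\jb{\Psi_{\mathbf m},(H_N-C\mathcal I)\Psi_{\mathbf m}},\qquad
\mathcal I=\sum_j\sum_{s\geq R^{0.95}}s^{-3.8}\,\one\big(\mu(B(x_j,4s))\geq s^{0.9}\big).
\end{equation}

We now fix $\mathbf m$ and one configuration in the support of $\Psi_{\mathbf m}$, with counts $n_q^0$. A configuration is \emph{admissible} if
\[
\big|\sqrt{n_q}-\sqrt{n_q^0}\big|\leq4s^{0.45}\qquad\text{whenever }R^{0.95}\leq s\leq r_\infty .
\]
Every configuration in the support of $\Psi_{\mathbf m}$ is admissible, and it stays so if one particle is moved anywhere. The length, defects and cells defined next depend only on $n^0$, so they are not differentiated when a particle moves.

A site is \emph{heavy} if $s\geq R$ and $n_q^0\geq s^{1-2\alpha}$. The local length is
\[
r(x)=\min\Big\{r_\infty,\ \min_{(s,y)\text{ heavy}}\big(s+|x-y|\big)\Big\}.
\]
It is $1$-Lipschitz and at least $R$. We put $\tau=r^{-1}+\sigma_-\leq2r^{-0.95}$, $r_j=r(x_j)$ and $\tau_j=\tau(x_j)$. Covering a ball by sites that are not heavy, we obtain for admissible configurations
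\begin{equation}\label{eq:morrey}
\mu(B(x,t))\lesssim t^{1-2\alpha},\qquad R\leq t\leq r(x)/10 .
\end{equation}
A \emph{defect} at $y$, of scale $s$, is a pair of nearest neighbors $q=(s,y)$, $q'=(s,y')$ with
\[
r(y)^{0.95}\leq s\leq r(y)/10,\qquad\big|\sqrt{n_q^0}-\sqrt{n^0_{q'}}\big|\geq s^{0.46}.
\]
A point $x$ is \emph{regular} if $r(x)<r_\infty$ and there is no defect in $B(x,100L(x))$, where $L(x)=r(x)^{1+5\gamma}$.

\begin{lem}\label{lem:flat}
Let $x$ be regular, $r=r(x)$, $L=L(x)$, and let $s$ be the scale in $(r^{1-5\gamma}/2,r^{1-5\gamma}]$. Then $r(\cdot)\sim r$ on $B(x,10L)$. There is $\rho_x\geq\frac12r^{-2-2\alpha}$ such that, for admissible configurations and $q=(s,y)$ with $|y-x|\leq20L$,
\[
|n_q-\rho_xs^3|\leq r^{-5\gamma}\rho_xs^3 .
\]
\end{lem}

\begin{proof}
Let $\Gamma$ be a large constant. We argue by induction on $\lfloor\log_\Gamma(r/R)\rfloor$. Let $t\leq20L$ be the largest radius such that $r(\cdot)\geq r/\Gamma$ on $B(x,t)$, and note that $t\geq r/2$. On $B(x,t+10s)$ we have $r/(2\Gamma)\leq r(\cdot)\leq22L$, so $s$ lies in the range allowed for defects. Each site of scale $s$ in this ball is joined inside the ball, in $O(L/s)$ steps, to the site $q_0$ nearest to $x$. As there are no defects, $\rho_x:=n^0_{q_0}s^{-3}$ satisfies
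\begin{equation}\label{eq:flat}
\big|\sqrt{n_qs^{-3}}-\sqrt{\rho_x}\big|\leq CLs^{-2.04}\leq r^{-1.02}
\end{equation}
for these sites.

Suppose that $t<20L$. There is then $x'$ with $|x'-x|=t$ and $r(x')=r/\Gamma$. This point is regular, and $r\geq\Gamma R$. By \eqref{eq:morrey} on $B(x,r/10)$ and \eqref{eq:flat}, the density at the site of scale $s$ nearest to $x'$ is at most $Cr^{-2-2\alpha}$, with $C$ independent of $\Gamma$. By induction and refinement it is at least $\frac13(r/\Gamma)^{-2-2\alpha}$. This is impossible for large $\Gamma$, so $t=20L$.

The heavy site $(s',y')$ realizing $r(x)$ has $r\geq s'\geq r(y')\geq r/\Gamma\geq s$. Refinement and \eqref{eq:flat} give $\rho_x\geq\frac12r^{-2-2\alpha}$, and then the bound on $n_q$. Finally, all sites of scale in $[2r,4r)$ located in $B(x,11L)$ are heavy, so $r(\cdot)\leq8r$ on $B(x,10L)$.
\end{proof}

To each regular point $x$ attach the half-open dyadic cube containing it with side in $(L(x)/2,L(x)]$. The maximal such cubes are disjoint and cover the regular points. Each of them, $Q$, comes from some point $x_Q$, with data $r_Q,L_Q,s_Q,\rho_Q$. Writing $f=\sum_q\chi_qf$, we get for Lipschitz $f$ supported in $B(x_Q,10L_Q)$
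\begin{equation}\label{eq:quad}
\Big|\int f\dd\mu-\rho_Q\int f\Big|\lesssim\rho_Qr_Q^{-5\gamma}\int\Big(|f(y)|+r_Q\sup_{B(y,4s_Q)}|\nabla f|\Big)\dd y .
\end{equation}
We call $Q$ a \emph{cell} if $\rho_Q\leq2R^{-2+\alpha}$. By \eqref{eq:morrey}, cells satisfy
\begin{equation}\label{eq:rhoQ}
r_Q^{-2-2\alpha}\lesssim\rho_Q\lesssim r_Q^{-2+\alpha},\qquad\text{and}\quad\rho_Q\sim r_Q^{-2-2\alpha}\ \text{ if }r_Q\geq10R .
\end{equation}
A particle is \emph{dense} if $\eta_R*\mu(x_j)\geq R^{-2+\alpha}$, which forces $r_j<10R$. A maximal cube that is not a cell has $r_Q<10R$, so by \eqref{eq:quad} all its particles are dense.

\subsection{Construction of the vector field}

\subsubsection*{The pair function}
Let $\mathcal S=\{R,2R,4R,\dots\}$. Choose a real radial $\psi\in C_c^\infty(B(0,1/2))$ with $\int_0^\infty|tk|^4\widehat\psi(tk)^2\dd t/t=1$, and let $\psi_t=t^{-3}\psi(\cdot/t)$. Let $\mathsf M$ be the non-negative square root of the matrix $4\pi(\sigma_++3\add\,e_3\otimes e_3)$. For $s\in\mathcal S$ we define a function with values in $\mathfrak h=L^2(\mathrm dt/t;\R^3)$ by
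\[
\Phi_s(x)(t)=\one_{I_s}(t)\,t^2\,\mathsf M\nabla(\psi_t*\phi_R)(x),\qquad I_R=(0,R],\quad I_s=(s/2,s]\ \ (s>R).
\]
Then $|\nabla^m\Phi_s(x)|\lesssim s^{-2-m}\one_{|x|\leq s}$ for each fixed $m$. Taking Fourier transforms,
\[
u^+(x-y)=\sum_{s\in\mathcal S}u_s^+(x-y),\qquad u_s^+(x-y)=\int\Phi_s(z-x)\cdot\Phi_s(z-y)\dd z .
\]
With a smooth dyadic partition of unity we also write $u^\flat=\sum_su_s^\flat$, where $u_s^\flat$ is even and $|\nabla^mu_s^\flat|\lesssim(s^{-1}+\sigma_-)s^{-1-m}\one_{|x|\leq2s}$.

Let $\kappa$ be a small constant. Set $\ell=\kappa r_Q$ on each cell $Q$ and $\ell=\kappa r$ elsewhere. Put $O_s=\{\ell\geq s\}$, $\vartheta_s=\phi_s*\one_{O_s}$, and
\[
w_s(x,y)=\int_{O_s}\Phi_s(z-x)\cdot\Phi_s(z-y)\dd z+\vartheta_s(x)\vartheta_s(y)u_s^\flat(x-y).
\]
Let $w=\sum_sw_s$, and let $w^\flat$ be the sum of the second terms. These functions are symmetric. Since $\ell\sim\kappa r$, we can fix $\kappa$ so that, for $m\leq3$,
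\begin{equation}\label{eq:ws}
|\nabla^mw_s(x,y)|\lesssim s^{-1-m}\,\one\big(|x-y|\leq2s\big)\,\one\big(s\leq r(x)/(1000p_0)\big).
\end{equation}
For $s\leq c\,r(x)$ we have $B(x,3s)\subset O_s$. Hence, with $r=r(x)$ and $\tau=\tau(x)$,
\begin{equation}\label{eq:diff}
|\nabla^m(u-w)|\lesssim(r+|x-y|)^{-1-m},\qquad|\nabla^m(u^\flat-w^\flat)|\lesssim\tau\,(r+|x-y|)^{-1-m},
\end{equation}
where $u$ and $u^\flat$ are evaluated at $x-y$.

\subsubsection*{The field at large scales}
For a defect $D$, name its two sites so that $n^0_{q'}>n_q^0$, and set
\[
Z_D(x)=-s^{-1.6}(n_{q'}^0)^{-1/2}\,(y'-y)\int_0^1\chi_q\big(x-t(y'-y)\big)\dd t .
\]
For a cell $Q$, write $r=r_Q$ and $u^+=u^<+u^Q+u^>$ according to whether $s\leq\kappa r$, $\kappa r<s\leq r^{1+2\alpha}$ or $s>r^{1+2\alpha}$. Let $\Phi^Q$ be the sum of the $\Phi_s$ in the middle range. With $Q'=\{z:B(z,r^{1+2\alpha})\subset Q\}$, define
\[
T:L^2(\R^3)\to L^2(Q';\mathfrak h),\quad Tf=(\Phi^Q*f)|_{Q'},\qquad\rho_Q'=(1+r^{-\alpha-\alpha\gamma/2})\rho_Q .
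\]
We have $\|T\|^2\leq\sup\widehat{u^Q}\lesssim r^{2+4\alpha}$, so $\rho_Q'\|T\|^2\leq\rho_Q'\sup\widehat{u^Q}\leq r^{6\alpha}$. By Jackson's theorem, a $1$-Lipschitz function on an interval of length $l$ is within $Cl/n$ of a polynomial of degree $n$. There is thus a polynomial $g_Q$ of degree $O(r^{14\alpha})$ with
\begin{equation}\label{eq:poly}
(1-2r^{-5\alpha})g\leq g_Q\leq(1-r^{-5\alpha})g\qquad\text{on }[0,r^{6\alpha}].
\end{equation}
Let $z_Q(x,y)$ be the kernel of $T^*g_Q(\rho_Q'TT^*)T$. It is smooth and supported in $Q\times Q$, and it vanishes for $|x-y|\geq Cr^{1+16\alpha}$. Since $\|g_Q(\rho_Q'TT^*)\|\leq1$ and $\|\nabla^m\Phi^Q\|_2\lesssim r^{-1/2-m}$, we have $|\nabla^mz_Q|\lesssim r^{-1-m}$. We put
\[
Z_Q(x)=-\sum_{k=1}^N\nabla_yz_Q(x,x_k),\qquad Z=\sum_DZ_D+\sum_QZ_Q,\qquad\omega=-\sum_Q\Delta_yz_Q .
\]
The notation $\Div Z$ refers to the variable $x$, at fixed configuration.

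\subsubsection*{Chains}
A \emph{chain} with root $i$ and length $p\in\{0,\dots,p_0\}$ consists of distinct particles $j_0=i,j_1,\dots,j_p$, labels $s_1,\dots,s_p\in\mathcal S$ and a last label $t\in\mathcal S\cup\{\infty\}$. If $t<\infty$ the chain is \emph{short}. It then contains one more particle $k$, distinct from the others, and its tip is $-\nabla_yw_t(x_{j_p},x_k)$. If $t=\infty$ the chain is \emph{long} and its tip is $Z(x_{j_p})$. We define
\[
F_i=\sum_{\text{chains with root }i}\nu(s_1,\dots,s_p,t)\,w_{s_1}(x_{j_0},x_{j_1})\cdots w_{s_p}(x_{j_{p-1}},x_{j_p})\times\text{tip},
\]
where $\nu(t)=1$ and
\begin{equation}\label{eq:nu}
\nu(s_1,\dots,s_p,t)=-\big(\one_{s_1<t}+\one_{s_1\leq t}\big)\sum_{l=1}^p\nu(s_l,s_{l-1},\dots,s_1)\,\nu(s_{l+1},\dots,s_p,t).
\end{equation}
By induction, $\nu$ is bounded and vanishes unless the last label is at least as large as all the others. Note that $\nu(s,\infty)=-2$.

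\subsection{Estimate on the energy}\label{sec:estimate}

We first name the main terms. Let
\begin{gather*}
h(x,y)=4\pi(b-\sigma_+)\eta_R(x-y)-\nabla_x\cdot\nabla_yw^\flat-|\nabla_yw|^2-2w\omega,\\
\mathcal P=\sum_s\int_{O_s^c}|\nabla\Phi_s*\mu|^2,\qquad\Sigma(x)=\sum_s\int_{O_s^c}|\nabla\Phi_s(z-x)|^2\dd z\lesssim r(x)^{-3},\\
\eps_j=\sum_{k\neq j}h(x_j,x_k)-\Sigma(x_j)+\omega(x_j,x_j).
\end{gather*}
Since $\frac12v=-\Delta u^++4\pi(b-\sigma_+)\eta_R$, we have the identity
\begin{equation}\label{eq:twobody}
\sum_{i<k}v(x_i-x_k)-\sum_{i\neq k}\big(\nabla_x\cdot\nabla_yw+|\nabla_yw|^2+2w\omega\big)(x_i,x_k)+\sum_i\omega(x_i,x_i)=\mathcal P+\sum_j\eps_j .
\end{equation}
Let $\mathcal P_\infty$ be the part of $\mathcal P$ with $s>r_\infty^{1+2\alpha}$, for which $O_s$ is empty.

For the errors, put $\lambda_{ij}=\jb{x_i-x_j}$ and $B_i=\{k\neq i:|x_k-x_i|\leq r_i/100\}$. For three distinct particles, let $\lambda_*$ and $\lambda^*$ be the smallest and largest of their three numbers $\lambda$. Define
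\[
\mathcal R=\sum_{i:\,r_i\geq1000R}\bigg(\tau_ir_i^{-\gamma}\sum_{j\in B_i}\lambda_{ij}^{-3}+\sum_{\substack{j,k\in B_i\\j\neq k}}\frac{\min(\lambda_*,r_i^{\alpha/2})}{\lambda_*^3\,(\lambda^*)^2}\bigg).
\]
Proposition \ref{prop:lower} follows from four lemmas, which we prove afterwards. The pointwise statements in them concern admissible configurations.

\begin{lem}[Large scales]\label{lem:Z}
We have $|Z(x)|\lesssim r(x)^{-1-\gamma}$. For any fixed $C$ and $R_0$ large enough,
\[
\mathcal Z:=\mathcal P+\sum_j\Big(\Div Z(x_j)-(1+Cr_j^{-\alpha-\alpha\gamma})|Z(x_j)|^2\Big)\geq\mathcal P_\infty+\sum_Ds_D^{-1.15},
\]
where $s_D$ is the scale of the defect $D$.
\end{lem}

\begin{lem}[Cancellation]\label{lem:chains}
We have $|F_i|\lesssim r_i^{-1-\gamma}+\sum_{k\in B_i}\lambda_{ik}^{-2}$ and, for a suitable $C$,
\[
\sum_i\big(\Div_{x_i}F_i-|F_i|^2\big)+\sum_{i<k}v(x_i-x_k)\geq\mathcal Z+\sum_j\big(\eps_j-Cr_j^{-4}\big)-C\mathcal R .
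\]
\end{lem}

\begin{lem}[Close particles]\label{lem:count}
With $\mathcal D$ and the expectations taken in $\Psi_{\mathbf m}$,
\[
\jb{\mathcal R}_{\Psi_{\mathbf m}}\lesssim R^{-2\alpha}\mathcal D+\Big\langle\sum_j\tau_jr_j^{-2-3.4\alpha}\Big\rangle_{\Psi_{\mathbf m}}.
\]
\end{lem}

\begin{lem}[Energy of a particle]\label{lem:particle}
For a cell $Q$ let
\[
G_Q=\rho_Q\int|k|^2\,\widehat{u^Q}{}^2\Big(1-g\big(\rho_Q\widehat{u^Q}\big)^2\Big)\dk .
\]
Then $G_Q\gtrsim\rho_Qr_Q^{-1-\alpha}$. At fixed $R$ we have $G_Q\geq(A-o(1))\rho_Q^{3/2}$ as $\rho_Q\to0$, uniformly in the other parameters. Moreover
\[
\sum_j\big(\eps_j-\tau_jr_j^{-2-3.3\alpha}\big)+\sum_Ds_D^{-1.15}\geq\sum_j\eps_j^*-C\mathcal R,
\]
where $\eps_j^*$ is given by the first case that applies:
\[
\eps_j^*=\begin{cases}
(1-r_Q^{-\alpha\gamma/3})G_Q-4\pi(1+r_Q^{-\alpha})\sigma_-\rho_Q&\text{if $x_j$ lies in a cell }Q,\\
R^{-3}&\text{if $j$ is dense},\\
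-r_\infty^{-2.9}&\text{if }r_j=r_\infty,\\
r_j^{-2.9}&\text{otherwise}.
\end{cases}
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
We first bound $\mathcal I$ in \eqref{eq:IMS}. The scales $s\geq r_j^{0.9}$ contribute $O(r_j^{-3.4})$. If $R^{0.95}\leq s<r_j^{0.9}$, then $r_j\geq1000R$ and $4s\leq r_j/100$. In this case the indicator is at most $Cs^{-1.8}$ times the number of pairs of other particles in $B(x_j,4s)$. Summing $s^{-5.6}$ over the scales allowed for a given triple gives $O((\lambda^*)^{-5})$. Hence $\mathcal I\lesssim\mathcal R+\sum_jr_j^{-3.4}$.

Now apply \eqref{eq:hardy} to $\Psi_{\mathbf m}$ and use the four lemmas. For large $R_0$, the term $\mathcal D$ absorbs the multiple of $R^{-2\alpha}\mathcal D$ coming from $\mathcal R$. We obtain
\begin{equation}\label{eq:master}
\jb{\Psi_{\mathbf m},(H_N-C\mathcal I)\Psi_{\mathbf m}}\geq\Big\langle\mathcal P_\infty+\sum_j\eps_j^*\Big\rangle_{\Psi_{\mathbf m}}.
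\end{equation}
If $\sigma\geq0$, this gives $H_N\geq-Nr_\infty^{-2.9}$, and we let $r_\infty\to\infty$.

For \eqref{eq:lower} we take $r_\infty=\rho^{-0.52}$, which is allowed for small $\rho$. By the definition of $\Phi_s$, we have $\mathcal P_\infty\geq4\pi\sigma_+\iint J(x-y)\dd\mu\dd\mu$, where
\[
\widehat J(k)=\widehat\phi(Rk)^2\Big(1-\int_0^{t_0}|tk|^4\widehat\psi(tk)^2\frac{\mathrm dt}t\Big)\in[0,1]
\]
for some $t_0\leq r_\infty^{1+2\alpha}$. The function $J$ has integral one and support in $|x|\leq R+t_0<\rho^{-1}$, so $J*\one_{\Omega'}=1$ on $\Omega$. The Cauchy-Schwarz inequality for this positive form gives $\mathcal P_\infty\geq4\pi\sigma_+N^2/|\Omega'|$.

It remains to show that $\eps_j^*$ exceeds the minimum in \eqref{eq:lower}, up to $o(\rho^{3/2})$. By \eqref{eq:morrey}, $\rho_j=o(\rho)$ whenever $r_j\geq20\rho^{-1/2}$. A particle outside the cells either satisfies this condition and $\eps_j^*\geq-\rho^{1.508}$, or it has $\eps_j^*\geq M\rho^{3/2}$.

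Let now $x_j\in Q$. By \eqref{eq:rhoQ}, $G_Q\geq c_R\rho_Q^{3/2}$ with $c_R>0$ depending on $R$. There is thus $M'$, depending on $M$ and $R$, such that $\eps_j^*\geq M\rho^{3/2}$ when $\rho_Q\geq M'\rho$. When $\rho_Q<M'\rho$,
\[
\eps_j^*\geq A\rho_Q^{3/2}-4\pi\sigma_-\rho_Q-o(\rho^{3/2}),
\]
and it suffices to check that $\rho_j=\rho_Q+o(\rho)$. If $r_j\geq20\rho^{-1/2}$, both densities are $o(\rho)$. Otherwise $s_Q\ll\rho^{-1/2}\ll L_Q$, and Lemma \ref{lem:flat} applies. Summing \eqref{eq:master} over $\mathbf m$ ends the proof.
\end{proof}

\subsubsection{Large scales: proof of Lemma \ref{lem:Z}}

For a defect,
\[
\Div Z_D=s^{-1.6}(n^0_{q'})^{-1/2}(\chi_{q'}-\chi_q),\qquad|Z_D|\leq s^{-0.6}(n^0_{q'})^{-1/2}(\chi_q+\chi_{q'})\leq s^{-1.06}.
\]
Admissibility gives $\sqrt{n_{q'}}-\sqrt{n_q}\geq s^{0.46}/2$ and $n_{q'}\sim n_{q'}^0$. Hence
\[
\sum_j\Div Z_D(x_j)\gtrsim s^{-1.14},\qquad\sum_j|Z_D(x_j)|^2\lesssim s^{-1.2}.
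\]
On the support of $Z_D$ the local length is comparable to its value at the defect. It follows that $|Z_D|\lesssim r^{-1.007}$ there, and that $O(\log s)$ supports overlap at each such point. These supports do not meet the cells, because $x_Q$ is regular. The defects therefore contribute at least $\sum_Ds_D^{-1.15}$ to $\mathcal Z$, and $|\sum_DZ_D|\lesssim r^{-1-\gamma}$.

For a cell, put $r=r_Q$, $\Xi=(\nabla\Phi^Q*\mu)|_{Q'}$ and $\mathsf g=g_Q(\rho_Q'TT^*)$. Then
\[
Z_Q=T^*\mathsf g\,\Xi,\qquad\sum_j\Div Z_Q(x_j)=-\jb{\Xi,\mathsf g\,\Xi},\qquad\mathcal P\geq\mathcal P_\infty+\sum_Q\|\Xi\|^2 .
\]
Since $\int\nabla\Phi_s=0$, \eqref{eq:quad} gives $|\Xi|\lesssim\rho_Qr^{-5\gamma}\log r$. The operator $\mathsf g$ enlarges supports by at most $Cr^{1+16\alpha}$, so
\[
|Z_Q|\lesssim r^{-1/2}\cdot\rho_Qr^{-5\gamma}\log r\cdot r^{\frac32(1+16\alpha)}\lesssim r^{-1-\gamma}.
\]
Next, $\|\nabla^mZ_Q\|_2\lesssim r^{1+2\alpha-m}\|\Xi\|$. The embedding $W^{3,1}\subset L^\infty$ on balls of radius $r$ gives $\int\sup_{B(y,4s_Q)}|\nabla f|\dd y\lesssim\sum_{m=1}^4r^{m-1}\|\nabla^mf\|_1$. Using this in \eqref{eq:quad} with $f=|Z_Q|^2$, we find
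\[
\sum_j|Z_Q(x_j)|^2\leq\rho_Q\|Z_Q\|_2^2+Cr^{5\alpha-5\gamma}\|\Xi\|^2 .
\]
The contribution of $Q$ to $\mathcal Z$ is therefore at least
\[
\big\langle\Xi,\big(1-\mathsf g-\rho_Q'TT^*\mathsf g^2-Cr^{5\alpha-5\gamma}\big)\Xi\big\rangle .
\]
This is non-negative, because $g_Q+tg_Q^2\leq1-r^{-5\alpha}$ by \eqref{eq:poly}. \qed

\subsubsection{Cancellation: proof of Lemma \ref{lem:chains}}

\subsubsection*{Step 1: Bounds on chains}
Consecutive particles of a chain, including the last particle of a short one, are said to form an edge. By \eqref{eq:ws}, a chain with an edge contributes only if $r_i\geq1000p_0R$ and all its particles are within $r_i/400$ of $x_i$. For $j,l$ and $k$ ranging over such particles, \eqref{eq:morrey} and the triangle inequality give
\begin{equation}\label{eq:sum}
\sum_{k:\,\lambda_{jk}\geq t}\lambda_{jk}^{-1}\lesssim\max(t,R)^{-2\alpha},\qquad\sum_k\lambda_{jk}^{-1}\lambda_{kl}^{-1}\lesssim\lambda_{jl}^{-1}.
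\end{equation}
Let $d$ be the largest $\lambda$ between two particles of a chain. For a short chain, $\nu\neq0$ forces $t\gtrsim d$. After summing absolute values over the labels, a chain is therefore bounded by
\begin{equation}\label{eq:weight}
Cd^{-1}\prod_{\text{edges}}\lambda^{-1}\ \text{ if it is short},\qquad Cr_i^{-1-\gamma}\prod_{\text{edges}}\lambda^{-1}\ \text{ if it is long}.
\end{equation}
We sum over the free particles using \eqref{eq:sum}. The short chains through a given $j\neq i$ add up to $O(\lambda_{ij}^{-2})$, and the long ones to $O(r_i^{-1-\gamma}\lambda_{ij}^{-1})$. This proves the bound on $F_i$. The short chains through two given particles $j,k\neq i$ add up to $O(\lambda_*^{-1}(\lambda^*)^{-2})$, because any two sides of the triangle $ijk$ have product at least $\lambda_*\lambda^*/2$.

\subsubsection*{Step 2: The exact cancellation}
In a chain of length $p\geq1$, the variable $x_i$ occurs only in the first factor and inside $Z$. By symmetry of $w_s$, differentiating the first factor gives
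\[
-\nu(s_1,\dots,s_p,t)\,\big[-\nabla_yw_{s_1}(x_{j_1},x_i)\big]\cdot w_{s_2}(x_{j_1},x_{j_2})\cdots w_{s_p}(x_{j_{p-1}},x_{j_p})\times\text{tip}.
\]
This is a self-avoiding path with a tip at each end. Now expand $\sum_i|F_i|^2$ over ordered pairs of chains with the same root. Consider the pairs that meet only at the root, are not both long, and have total length $p-1<p_0$. They produce the same paths, with the root at one of $j_1,\dots,j_p$. Exchanging the two chains, we may assume that the first has the smaller last label, at the price of the factor $\one_{s_1<t}+\one_{s_1\leq t}$. By \eqref{eq:nu}, the two contributions to $\sum_i(\Div_{x_i}F_i-|F_i|^2)$ cancel.

\subsubsection*{Step 3: The rest of the divergence}
The chains of length zero give
\[
-\sum_{i\neq k}\nabla_x\cdot\nabla_yw(x_i,x_k)+\sum_i\big(\Div Z(x_i)+\omega(x_i,x_i)\big).
\]
In a long chain of length $p\geq1$, the derivative inside $Z$ replaces the tip by $\omega(x_{j_p},x_i)$. For $p=1$ this gives $-2\sum_{i\neq k}(w\omega)(x_i,x_k)$. For $p\geq2$ it is at most $C\sum r_i^{-3}\lambda_{ij}^{-1}\lambda_{jk}^{-1}\lesssim\mathcal R$, the sum being over distinct particles $i,j,k$ as in Step 1.

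\subsubsection*{Step 4: The rest of the square}
Two short chains of length zero with the same last particle give $\sum_{i\neq k}|\nabla_yw(x_i,x_k)|^2$. Four classes of pairs remain.

(a) Two short chains share a particle $j\neq i$, and one of them has a third particle $k$. By Step 1 these terms are at most $C\sum\lambda_{ij}^{-2}\lambda_*^{-1}(\lambda^*)^{-2}\lesssim\mathcal R$.

(b) A short and a long chain share a particle $j\neq i$. These terms are at most $C\sum r_i^{-1-\gamma}\lambda_{ij}^{-3}\lesssim\mathcal R$.

(c) The chains meet only at the root, are not both long, and have total length at least $p_0$. They form a path with at least $p_0$ edges. By \eqref{eq:weight} its weight is at most $C\lambda_{\min}^{-1}d^{-1}\prod\lambda^{-1}$, where $\lambda_{\min}$ is its shortest edge and $d$ now refers to the whole path. By \eqref{eq:sum}, the paths with $\lambda_{\min}>r_i^{\alpha/2}$ add up to $O(r_i^{-\alpha^2p_0})=O(r_i^{-4})$. In the other paths we keep the shortest edge and an adjacent one, and we sum over the remaining particles. This leaves $C\lambda_*^{-2}(\lambda^*)^{-2}$ with $\lambda_*\leq r_i^{\alpha/2}$, which is covered by $\mathcal R$.

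(d) Both chains are long. The long chains with root $i$ add up to $Z(x_i)+O(\sum_j\lambda_{ij}^{-1}|Z(x_j)|)$. By the Cauchy-Schwarz inequality and \eqref{eq:sum}, this class is at most
\[
\sum_i|Z(x_i)|^2+C\sum_{i:\,r_i\geq1000R}|Z(x_i)|^2\sum_{j\in B_i}\lambda_{ij}^{-1}.
\]
The terms with $\lambda_{ij}\geq r_i^{(1+\gamma)/2}$ give the factor $Cr_i^{-\alpha-\alpha\gamma}$ in $\mathcal Z$. For the others, $|Z(x_i)|^2\lambda_{ij}^{-1}\lesssim r_i^{-1-\gamma}\lambda_{ij}^{-3}$, which is covered by $\mathcal R$.

The lemma now follows from \eqref{eq:twobody}. \qed

\subsubsection{Close particles: proof of Lemma \ref{lem:count}}

Since $r$ is Lipschitz, we can cover $\{r\geq1000R\}$ by balls $B(y,r(y)/100)$ centered in this set, so that the larger balls $B=B(y,r(y)/40)$ have bounded overlap. It is enough to treat the pairs and triples contained in one such $B$. Write $r=r(y)$ and $\mathcal D_B=\sum_i\|\one_B(x_i)(\nabla_{x_i}+F_i)\Psi_{\mathbf m}\|^2$.

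Fix all particles but the $i$-th, so that $f:x_i\mapsto\Psi_{\mathbf m}$ does not vanish identically. The configuration is then admissible for every $x_i$. Let $I$ be the operator on $B$ with kernel $|x-x'|^{-2}$. By Lemma \ref{lem:chains} and \eqref{eq:morrey},
\[
\sup_BI(|F_i|)\lesssim r^{-\gamma}+\sup_{x\in B}\sum_{k\neq i:\,|x_k-y|\leq r/25}\jb{x-x_k}^{-1}\lesssim R^{-2\alpha}.
\]
The triangle inequality then gives the bound $I|F_i|I\leq CR^{-2\alpha}I$ between kernels, as in the theory of Kato class drifts \cite{CraZha-87}. Let $\bar f$ be the mean of $|f|$ on $B$. The pointwise Poincar\'e inequality $|f|\leq\bar f+CI|\nabla f|$ of \cite[Lemma 7.16]{GilTru} implies
\[
|f|\leq\bar f+CI|(\nabla+F_i)f|+CI(|F_i||f|).
\]
Since $f$ is bounded, iteration yields $|f|\leq2\bar f+CI|(\nabla+F_i)f|$. The kernel of $I^2$ is $O(|x-x'|^{-1})$. By the Schur test, for any $V\geq0$ on $B$,
\begin{equation}\label{eq:onebody}
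\int_BV|f|^2\lesssim r^{-3}\int_BV\int_B|f|^2+\sup_B\big(V*|x|^{-1}\big)\int_B|(\nabla+F_i)f|^2 .
\end{equation}

We apply this three times, then integrate over the other particles and sum over $i$. All sums below run over distinct particles in $B$, and expectations are in $\Psi_{\mathbf m}$. We use $\mu(B)\lesssim r^{1-2\alpha}$, the first bound in \eqref{eq:sum}, and
\[
\big(\jb{\cdot}^{-2}\one_{\jb{\cdot}\leq t}\big)*|x|^{-1}\lesssim t\jb{x}^{-1},\qquad\big(\jb{\cdot}^{-3}\one_{\jb{\cdot}\leq r}\big)*|x|^{-1}\lesssim\jb{x}^{-1}\log r .
\]
The choices $V(x_i)=\sum_j\lambda_{ij}^{-3}$ and $V(x_i)=r^{-1}\sum_j\lambda_{ij}^{-2}$ give
\begin{equation}\label{eq:pairs}
\frac1{\log r}\Big\langle\sum_{i,j}\lambda_{ij}^{-3}\Big\rangle+\frac1r\Big\langle\sum_{i,j}\lambda_{ij}^{-2}\Big\rangle\lesssim r^{-2-2\alpha}\jb{\mu(B)}+R^{-2\alpha}\mathcal D_B .
\end{equation}
This handles the pairs in $\mathcal R$. For the triples we may let $i,j$ be the closest pair, and take
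\[
V(x_i)=\sum_{j,k}\min(\lambda_{ij},r^{\alpha/2})\,\lambda_{ij}^{-3}\,\one(\lambda_{ij}\leq\lambda_{jk})\,\lambda_{jk}^{-2}.
\]
Then $V*|x|^{-1}\lesssim\sum_{j,k}\jb{x-x_j}^{-1}\lambda_{jk}^{-1}\lesssim R^{-4\alpha}$ and $\int_BV\lesssim r^{\alpha/2}\log r\sum_{j,k}\lambda_{jk}^{-2}$. By \eqref{eq:onebody} and \eqref{eq:pairs}, the triples contribute at most
\[
Cr^{-3-3.5\alpha}\log r\,\jb{\mu(B)}+CR^{-2\alpha}\mathcal D_B .
\]
Summing over $B$ proves the lemma. \qed

\subsubsection{Energy of a particle: proof of Lemma \ref{lem:particle}}

We have $\widehat{u^Q}=\widehat U\,\widehat\phi(Rk)^2\int_{t_1}^{t_2}|tk|^4\widehat\psi(tk)^2\dd t/t$, with $t_1\leq r_Q$ and $t_2\geq r_Q^{1+2\alpha}/2$. For $r_Q^{1+\alpha}k$ in a compact subset of $\R^3\setminus\{0\}$, the factor multiplying $\widehat U$ tends to one as $r_Q\to\infty$, uniformly in $R\leq r_Q$. Restricting the integral to $1\leq r_Q^{1+\alpha}|k|\leq2$ and $|k_3|\geq|k|/2$, where $\rho_Q\widehat{u^Q}\gtrsim1$, gives the first bound on $G_Q$. The second follows from \eqref{eq:A2} and \eqref{eq:rhoQ}, after rescaling $k$ by $\sqrt{\rho_Q}$.

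\subsubsection*{Step 1: A rough bound}
By \eqref{eq:scatt},
\[
h=\nabla_x\cdot\nabla_y(u^\flat-w^\flat)+\nabla_y(u-w)\cdot\nabla_y(u+w)-2w\omega .
\]
With $r=r(x)$ and $\lambda=\jb{x-y}$, the bounds \eqref{eq:ws} and \eqref{eq:diff} give
\begin{equation}\label{eq:h}
|\nabla_y^mh|\lesssim\tau r^{-1}\lambda^{-2-m}\,\one\big(|x-y|\leq\max(R,r/100)\big),\qquad m=0,1 .
\end{equation}
Multiply $h$ by a smooth function of $\lambda/r^{1-\gamma}$ which vanishes on $[0,1]$ and equals one on $[2,\infty)$. This changes $h$ only where $r\geq1000R$, and by at most $C\tau r^{-\gamma}\lambda^{-3}$. At the cost of $C\mathcal R$, we may thus replace $\eps_j$ by the resulting quantity $\eps_j'$.

If $r_j\geq1000R$, we count the particles in the support of $h(x_j,\cdot)$ by \eqref{eq:morrey}. If $r_j<1000R$, then $h(x_j,y)=4\pi(b-\sigma_+)\eta_R(x_j-y)\geq0$. In both cases
\begin{equation}\label{eq:rough}
\eps_j'\geq-C\tau_jr_j^{-2+2\gamma}\geq-r_j^{-2.94}.
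\end{equation}

\subsubsection*{Step 2: Particles outside the cells}
A dense particle has $\eps_j'\geq cR^{-3+\alpha}-CR^{-3}$, which is enough since $\tau_j\leq2R^{-1}$. If $r_j=r_\infty$, we use \eqref{eq:rough}. Any other particle outside the cells is at a point that is not regular, so there is a defect within distance $100r_j^{1+5\gamma}$. We charge $2r_j^{-2.9}$ to that defect, which covers $\eps_j^*$ and the errors.

The particles charged to $D$ have $r_j\gtrsim s_D^{1/(1+5\gamma)}$. Those with $r_j\in[t,2t)$ number $O(t^{1+\alpha+15\gamma})$. For $t\geq10R$ this follows from \eqref{eq:morrey}. For $t<10R$ it holds because a particle that is not dense has $O(R^{1+\alpha})$ particles within distance $cR$. The total charge to $D$ is thus $O(s_D^{-1.8})$, which is less than $s_D^{-1.15}$.

\subsubsection*{Step 3: Particles in a cell}
Write $r=r_Q$ and $\tau=r^{-1}+\sigma_-$. The particles of $Q$ within distance $r^{1+17\alpha}$ of its boundary form a fraction $O(r^{17\alpha-5\gamma})$ of the total, and for them we use \eqref{eq:rough}. Near any other particle $x_j$, the kernels $w$ and $z_Q$ are translation invariant. There $w=u^<+w^\flat$, and $z_Q$ has Fourier transform $\widehat{u^Q}g_Q(\rho_Q'\widehat{u^Q})$, because $g_Q$ is a polynomial of degree $O(r^{14\alpha})$. By \eqref{eq:quad} and \eqref{eq:h},
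\[
\eps_j'=\rho_Q\int h(x_j,y)\dd y-\Sigma(x_j)+\omega(x_j,x_j)+O(\tau\rho_Qr^{-\gamma}).
\]
The definitions of $h$ and $\sigma$ give
\[
\int h\dd y=-4\pi\sigma_-+\|\nabla u\|_2^2-\|\nabla w\|_2^2-2\int w\omega .
\]
By \eqref{eq:uflat} and \eqref{eq:diff}, replacing $u$ by $u^+$ and $w$ by $u^<$ changes this by $O(\tau r^{-1}\log r)$. Let $t_<,t,t_>$ be the Fourier transforms of $\rho_Qu^<$, $\rho_Qu^Q$, $\rho_Qu^>$, and $\mathsf g=g_Q(\rho_Q'\widehat{u^Q})\in[0,1]$. Up to $O(\tau\rho_Q^2r^{-\gamma})$, the quantity $\rho_Q(\eps_j'+4\pi\sigma_-\rho_Q)$ equals
\[
\int|k|^2\Big((t_<+t+t_>)^2-t_<^2-2t_<t\mathsf g-t-t_>+t\mathsf g\Big)\dk\geq\int|k|^2\big(t^2-t+t\mathsf g-t_>\big)\dk .
\]
By \eqref{eq:poly}, $\mathsf g\geq g(t)-r^{-\alpha-\alpha\gamma/2}t-2r^{-5\alpha}$. Moreover $t^2-t+tg(t)=t^2(1-g(t)^2)$ and
\[
\int|k|^2t^2\lesssim\rho_Q^2r^{-1},\qquad\int|k|^2t\lesssim\rho_Qr^{-3},\qquad\int|k|^2t_>\lesssim\rho_Qr^{-3-6\alpha}.
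\]
Using $r^{-2}\lesssim\rho_Qr^{2\alpha}$, we arrive at
\[
\eps_j'\geq G_Q-4\pi\sigma_-\rho_Q-C\rho_Qr^{-1-\alpha-\alpha\gamma/2}-C\tau\rho_Qr^{-\gamma}.
\]
The terms $\tau_jr_j^{-2-3.3\alpha}$, and the bound \eqref{eq:rough} in the boundary layer, cost $O(\tau\rho_Qr^{-1.3\alpha})$ per particle of $Q$. Since $G_Q\gtrsim\rho_Qr^{-1-\alpha}$, all these losses are covered by the two factors in $\eps_j^*$. \qed

\subsection{The upper bound}

We prove Proposition \ref{prop:upper}. Under its assumptions $U$ is fixed. Let $\xi=\rho^{-1/2}$ and $\eps>0$. In this section constants may depend on $R$ and $\eps$, and the letters $w$, $t$, $y$ receive new meanings.

\subsubsection*{Step 1: The Jastrow factor}
Let $t=\widehat U$. For a function $y\geq0$, set
\[
\mathcal B(y)=\int|k|^2\,\frac{(t-y)^2+2yt^2}{1+2y}\dk .
\]
By \eqref{eq:A2}, $\mathcal B(tg(t))=A$. We claim that there are even functions $0\leq\chi,Y_0\in C_c^\infty$, with $\chi(0)=1$ and $Y_0>0$ on $\operatorname{supp}\chi$, such that
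\[
Y=\chi U+Y_0\quad\text{satisfies}\quad\widehat Y\geq0,\qquad\mathcal B(\widehat Y)\leq A+\eps .
\]
First modify $tg(t)$ with smooth radial cutoffs, so that it vanishes near $k=0$ and equals $t$ for large $k$. By dominated convergence, this can be done with an arbitrarily small change of $\mathcal B$. The result is $\widehat{Y_1}$, where $Y_1-U$ is smooth and $Y_1$ decays rapidly with its derivatives. Next take $\chi=\eta_l/\eta_l(0)$. Then $\widehat{\chi Y_1}\geq0$, and $\chi Y_1-Y_1\to0$ in $H^1$ as $l\to\infty$, so $\mathcal B$ again changes little. Finally add $C'\eta_{l'}/\eta_{l'}(0)$, with $C'>2\sup|\chi(Y_1-U)|$ and $l'$ large. The derivative in $y$ of the fraction in $\mathcal B$ is at most $1/2$, so this costs $O(C'l'^{-2})$. The claim is proved.

We set $y=\widehat Y$ and
\[
w(x)=\chi(x/\xi)u(x)+\xi^{-1}Y_0(x/\xi).
\]
By \eqref{eq:uflat}, $w\geq0$ for small $\rho$. We have $|\nabla^mw|\lesssim\jb{x}^{-1-m}\one_{|x|\leq C\xi}$ for $m\leq2$, and $\xi w(\xi\,\cdot)\to Y$ in $L^1\cap L^2$. Hence $\rho\widehat w(\cdot/\xi)\to y$ uniformly and in $L^2$. In particular $\rho\widehat w\geq-o(1)$.

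\subsubsection*{Step 2: The pair correlation}
On a torus $\T$ with sides much longer than $\xi$, consider the probability measure on finite configurations with weights proportional to
\[
\frac1{n!}\big(\rho e^{2\rho\int w}\big)^n\exp\Big(-2\sum_{i<j}w(x_i-x_j)\Big).
\]
Put $\varphi=w*(\mu-\rho)\geq-C$ and $\zeta=e^{-2\varphi}-1$, which is bounded. All estimates in this step are uniform in $\T$. Consider the random measure $W=\mu-\rho(1+\zeta)$. Singling out one particle in the definition of the expectation gives the Georgii-Nguyen-Zessin identity, in the form
\begin{equation}\label{eq:GNZ}
\E\big[W(f)G(\mu)\big]=\rho\int f(x)\,\E\Big[(1+\zeta(x))\big(G(\mu+\delta_x)-G(\mu)\big)\Big]\dd x .
\end{equation}
Adding a particle at $x$ changes $W(f)$ by
\begin{equation}\label{eq:add}
f(x)+\rho\int f(x')(1+\zeta(x'))\big(1-e^{-2w(x-x')}\big)\dd x',
\end{equation}
which is at most $|f|+C\rho\,w*|f|$ in modulus. Since $\rho\|w\|_1\lesssim1$, the choices $G=1$, $W(f)$ and $W(f)^3$ yield
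\[
\E W(f)=0,\qquad\E W(f)^2\lesssim\rho\|f\|_2^2,\qquad\E W(f)^4\lesssim\rho^2\|f\|_2^4+\rho\|f\|_4^4 .
\]
Let $\widetilde w$ solve $\widetilde w+2\rho\,w*\widetilde w=w$, and let $\varphi_0=\widetilde w*W$. We have $\|\widetilde w\|_2^2\lesssim\xi$ and $\|\widetilde w-w\|_\infty\lesssim\xi^{-1}$, so $\|\widetilde w\|_4\lesssim1$. Therefore $\E\varphi_0^4\lesssim\xi^{-2}$.

We claim that $\Theta=\zeta+2\varphi_0$ satisfies $\E\Theta^2\lesssim\xi^{-2}$. The definitions give $\varphi-\varphi_0=\rho\,w*\Theta$. By translation invariance and Parseval's identity,
\[
\E(\varphi-\varphi_0)^2\lesssim\E\Theta^2,\qquad\E\,\Theta(\varphi-\varphi_0)\geq-o(1)\,\E\Theta^2 .
\]
Let $\varphi_1$ be the truncation of $\varphi_0$ to $[-1,1]$, and $\Theta_1=e^{-2\varphi}-e^{-2\varphi_1}$. Both $\Theta-\Theta_1$ and $\varphi_0-\varphi_1$ are $O(\varphi_0^2)$. The function $e^{-2x}$ is decreasing and Lipschitz on $[-C,\infty)$, so $\Theta_1(\varphi-\varphi_1)\leq-c\Theta_1^2$. It follows that
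\[
\E\,\Theta(\varphi-\varphi_0)\leq-c\,\E\Theta^2+C\,\E\varphi_0^4,
\]
which proves the claim.

In particular, the density is $\bar\rho=\rho(1+\E\zeta)=\rho(1+O(\xi^{-1}))$, and $\E\zeta^2\lesssim\xi^{-1}$. By \eqref{eq:GNZ}, \eqref{eq:add} and $\rho\int w^2\lesssim\xi^{-1}$, the covariance of $W$ is the Fourier multiplier $\rho(1+2\rho\widehat w+O(\xi^{-1}))$. Singling out two particles, we find the pair density
\begin{equation}\label{eq:rho2}
\rho^{(2)}(x)=\rho^2e^{-2w(x)}\,\E\big[(1+\zeta(x))(1+\zeta(0))\big]=\bar\rho^2e^{-2w(x)}\big(1+c_0^{\mathrm{per}}(x)+c_1(x)\big).
\end{equation}
Here $c_0^{\mathrm{per}}$ is the periodization of the Schwartz function with $\widehat{c_0}=4\rho\widehat w^2/(1+2\rho\widehat w)$. The Fourier coefficients of $c_1$ have absolute sum $O(\xi^{-3/2})$, by the Cauchy-Schwarz inequality and $\zeta=-2\varphi_0+\Theta$.

\subsubsection*{Step 3: The energy of a block}
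Let $\T$ have sides $L-2\sqrt L$, $L-2\sqrt L$ and $L^2-2\sqrt L$. Choose a smooth $\vartheta$ supported in the block $(0,L)^2\times(0,L^2)$, with $|\nabla\vartheta|\lesssim L^{-1/2}$, such that the periodization of $\vartheta^2$ is one. Let $\Psi_n$ be the normalized function $\mathrm{const}\cdot e^{-\sum_{i<j}w(x_i-x_j)}$ on $\T^n$, extended periodically and multiplied by $\prod_j\vartheta(x_j)$. It is normalized in $\R^{3n}$ and has density $n\vartheta^2/|\T|$.

On the torus, an integration by parts shows that the kinetic energy is the expectation of $\sum_{i<j}\Delta w(x_i-x_j)$; this is the identity of Jackson and Feenberg \cite{JacFee-61}. Averaging over $n$, we get
\[
\frac{\E\jb{\Psi_n,H_n\Psi_n}}{|\T|}=\frac12\int_{\R^3}(\Delta w+v\Gamma_L)\rho^{(2)}+O(L^{-1}),\qquad\Gamma_L(x)=\frac1{|\T|}\int\vartheta^2(x')\vartheta^2(x+x')\dd x' .
\]
We have $\widehat{\Gamma_L}\geq0$, $0\leq\Gamma_L\leq1$, and $\Gamma_L\to1$ pointwise. Moreover $\int v\Gamma_L\to8\pi b$. Indeed, $\vartheta^2$ differs from the indicator of the block by $o(|\T|^{1/2})$ in $L^2$, and $\widehat v(k_1/L,k_2/L,k_3/L^2)\to8\pi b$ almost everywhere.

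Write
\[
J=(v+\Delta w)e^{-2w}=v+\Delta w+J_1,\qquad|J_1|\lesssim\jb{x}^{-4}.
\]
The Fourier transforms of $v\Gamma_L$ and $\Delta w$ are bounded uniformly in $L$ and $\xi$. For the latter, this follows from \eqref{eq:scatt}, since $\Delta w-\chi(\cdot/\xi)\Delta u$ is bounded in $L^1$. Thus \eqref{eq:rho2} gives
\[
\frac{\E\jb{\Psi_n,H_n\Psi_n}}{|\T|}=\frac{\bar\rho^2}2\Big(8\pi b+\int J_1+\int\widehat J\,\widehat{c_0}\dk+O(\xi^{-3/2})\Big)+o_{L\to\infty}(1).
\]
By \eqref{eq:scatt}, integration by parts and dominated convergence,
\[
8\pi b+\int J_1=8\pi\sigma+2\int|\nabla(u-w)|^2e^{-2w}=8\pi\sigma+\frac2\xi\int|k|^2(t-y)^2\dk+o(\xi^{-1}).
\]
This also shows that $\widehat J(k/\xi)\to|k|^2(2t-y)$ boundedly. Therefore
\[
\xi\int\widehat J\,\widehat{c_0}\dk\to\int|k|^2(2t-y)\frac{4y^2}{1+2y}\dk .
\]
Adding the two terms, we obtain
\begin{equation}\label{eq:block}
\frac{\E\jb{\Psi_n,H_n\Psi_n}}{|\T|}=4\pi\sigma\bar\rho^2+\big(\mathcal B(y)+o(1)\big)\rho^{5/2}+o_{L\to\infty}(1).
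\end{equation}

\subsubsection*{Step 4: Stacking the blocks}
Carry out this construction at the two densities $\rho(1\pm\rho^{3/8})$. For large $L$, some mixture of the two resulting distributions has mean particle number exactly $\rho L^4$. In this mixture the mean of $\bar\rho^2$ is $\rho^2+O(\rho^{11/4})+o_{L\to\infty}(1)$.

We place independent samples of the mixture in consecutive blocks along the $x_3$-axis, and symmetrize their product. The supports are disjoint, so the energy is the sum of the block energies and of the interactions between their densities. The integral of $|v(x-x')|$ over $x$ in one block and $x'$ in the rest of the tube is $O(L^3)$. Since $\E n^2\lesssim L^8$, these interactions cost $O(L^{-1})$ per unit volume.

Fill in this way a fraction $1-\delta$ of $\Omega_{N,L}$. By the law of large numbers, as $N\to\infty$ about $\delta N$ particles remain. We spread them over the remaining blocks in product states, at an energy per block bounded in terms of $L$. Letting $N\to\infty$, $\delta\to0$ and $L\to\infty$ in this order, \eqref{eq:block} gives $e^+(\rho)\leq4\pi\sigma\rho^2+(A+\eps+o(1))\rho^{5/2}$. \qed

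\subsection{Proof of Theorem \ref{theo:main}}

\subsubsection*{Proof of 1)}
If $a\geq\add$, then $H_N\geq0$ by Proposition \ref{prop:lower}. As $b\uparrow b_c$, the ratio $\sigma_-/\sqrt{\rho_*}$ is constant, so Proposition \ref{prop:upper} gives
\begin{equation}\label{eq:bind}
e_\infty\leq\frac{e^+(\rho_*)}{\rho_*}\leq(1-o(1))\,e_*<0 .
\end{equation}
Since $\eta_R\geq0$, the operator $H_N$ is non-decreasing in $b$. Hence $e_\infty<0$ for every $b<b_c$, that is, whenever $a<\add$.

\subsubsection*{Proof of 2)}
Apply \eqref{eq:lower} with $\rho=\rho_*$ and a fixed $M\geq\sigma_-/\sqrt{\rho_*}$. As $\sigma_+=0$, the set $\Omega$ drops out, and in the whole space
\[
H_N\geq\sum_j\min\big\{\mathcal E(\rho_j)/\rho_j,\,0\big\}-o(1)|e_*|N,
\]
uniformly in $N$. With $x=\rho_j/\rho_*$ we have $\mathcal E(\rho_j)/\rho_j=|e_*|(2x^{3/2}-3x)$. So for each $\eps>0$ there is $c_\eps>0$ such that
\[
H_N\geq(1+o(1))\,e_*N+c_\eps|e_*|\,\#\{j:|\rho_j-\rho_*|>\eps\rho_*\}.
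\]
Together with \eqref{eq:bind}, this proves both statements, with $\eps'=\eps c_\eps/2$.

\subsubsection*{Proof of 3)}
The upper bound is Proposition \ref{prop:upper}. For the lower bound, use \eqref{eq:lower} with $M\geq\frac52A$. By convexity,
\[
x\min\{Ax^{3/2},M\rho^{3/2}\}\geq\tfrac52A\rho^{3/2}x-\tfrac32A\rho^{5/2},\qquad x\geq0 .
\]
Summing over the cubes of the tiling that meet $\Omega$, we obtain
\[
E(N,\Omega)\geq4\pi\sigma\frac{N^2}{|\Omega'|}+\big(\tfrac52A-\eps\big)\rho^{3/2}N-\tfrac32A\rho^{5/2}|\Omega'| .
\]
For $\Omega=\Omega_{N,L}$ we have $N=\rho|\Omega|$, and $|\Omega'|/|\Omega|\to1$ as $N\to\infty$ and then $L\to\infty$. Thus $e^-(\rho)\geq\mathcal E(\rho)-\eps\rho^{5/2}$ for small $\rho$. \qed

\begin{thebibliography}{99}

\bibitem{Baillie-16}
{\sc D.~Baillie, R.~M. Wilson, R.~N. Bisset, and P.~B. Blakie}, {\em Self-bound dipolar droplet: A localized matter wave in free space}, Phys. Rev. A, 94 (2016), p.~021602.

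\bibitem{BBCOS-26}
{\sc G.~Basti, M.~Brooks, S.~Cenatiempo, A.~Olgiati, and B.~Schlein}, {\em The Lee-Huang-Yang energy for a dilute gas of hard spheres: an upper bound}, arXiv:2603.13084 (2026).

\bibitem{BBCOS-26b}
{\sc G.~Basti, M.~Brooks, S.~Cenatiempo, A.~Olgiati, and B.~Schlein}, {\em Lee-Huang-Yang energy for dilute Bose gases: an upper bound for general potentials}, arXiv:2609.25314 (2026).

\bibitem{BasCenSch-21}
{\sc G.~Basti, S.~Cenatiempo, and B.~Schlein}, {\em A new second-order upper bound for the ground state energy of dilute Bose gases}, Forum Math. Sigma, 9 (2021), e74.

\bibitem{BriSol-20}
{\sc B.~Brietzke and J.~P. Solovej}, {\em The second-order correction to the ground state energy of the dilute Bose gas}, Ann. Henri Poincar\'e, 21 (2020), pp.~571--626.

\bibitem{Cherny-19}
{\sc A.~Yu. Cherny}, {\em Low-density expansions for the homogeneous dipolar Bose gas at zero temperature}, arXiv:1910.05489 (2019).

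\bibitem{Chomaz-16}
{\sc L.~Chomaz, S.~Baier, D.~Petter, M.~J. Mark, F.~W\"achtler, L.~Santos, and F.~Ferlaino}, {\em Quantum-fluctuation-driven crossover from a dilute Bose-Einstein condensate to a macrodroplet in a dipolar quantum fluid}, Phys. Rev. X, 6 (2016), p.~041039.

\bibitem{Review}
{\sc L.~Chomaz, I.~Ferrier-Barbut, F.~Ferlaino, B.~Laburthe-Tolra, B.~L. Lev, and T.~Pfau}, {\em Dipolar physics: A review of experiments with magnetic quantum gases}, arXiv:2201.02672 (2022).

\bibitem{CraZha-87}
{\sc M.~Cranston and Z.~Zhao}, {\em Conditional transformation of drift formula and potential theory for $\frac12\Delta+b(\cdot)\cdot\nabla$}, Comm. Math. Phys., 112 (1987), pp.~613--625.

\bibitem{Dyson-57}
{\sc F.~J. Dyson}, {\em Ground-state energy of a hard-sphere gas}, Phys. Rev., 106 (1957), pp.~20--26.

\bibitem{FeyCoh-56}
{\sc R.~P. Feynman and M.~Cohen}, {\em Energy spectrum of the excitations in liquid helium}, Phys. Rev., 102 (1956), pp.~1189--1204.

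\bibitem{FouSol-20}
{\sc S.~Fournais and J.~P. Solovej}, {\em The energy of dilute Bose gases}, Ann. of Math. (2), 192 (2020), pp.~893--976.

\bibitem{FouSol-23}
{\sc S.~Fournais and J.~P. Solovej}, {\em The energy of dilute Bose gases II: the general case}, Invent. Math., 232 (2023), pp.~863--994.

\bibitem{GilTru}
{\sc D.~Gilbarg and N.~S. Trudinger}, {\em Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{GiuSei-09}
{\sc A.~Giuliani and R.~Seiringer}, {\em The ground state energy of the weakly interacting Bose gas at high density}, J. Stat. Phys., 135 (2009), pp.~915--934.

\bibitem{JacFee-61}
{\sc H.~W. Jackson and E.~Feenberg}, {\em Perturbation method for low states of a many-particle boson system}, Ann. Phys., 15 (1961), pp.~266--295.

\bibitem{Jastrow-55}
{\sc R.~Jastrow}, {\em Many-body problem with strong forces}, Phys. Rev., 98 (1955), pp.~1479--1484.

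\bibitem{LHY-57}
{\sc T.~D. Lee, K.~Huang, and C.~N. Yang}, {\em Eigenvalues and eigenfunctions of a Bose system of hard spheres and its low-temperature properties}, Phys. Rev., 106 (1957), pp.~1135--1145.

\bibitem{LieYng-98}
{\sc E.~H. Lieb and J.~Yngvason}, {\em Ground state energy of the low density Bose gas}, Phys. Rev. Lett., 80 (1998), pp.~2504--2507.

\bibitem{LimPel-11}
{\sc A.~R.~P. Lima and A.~Pelster}, {\em Quantum fluctuations in dipolar Bose gases}, Phys. Rev. A, 84 (2011), p.~041604.

\bibitem{LuoSty-21}
{\sc Y.~Luo and A.~Stylianou}, {\em On 3d dipolar Bose-Einstein condensates involving quantum fluctuations and three-body interactions}, Discrete Contin. Dyn. Syst. Ser. B, 26 (2021), pp.~3455--3477.

\bibitem{NguZes-79}
{\sc X.~X. Nguyen and H.~Zessin}, {\em Integral and differential characterizations of the Gibbs process}, Math. Nachr., 88 (1979), pp.~105--115.

\bibitem{Olivieri-25}
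{\sc M.~Olivieri}, {\em A Lee-Huang-Yang type expansion for the thermodynamic energy density of a dilute mixture of Bose gases}, arXiv:2505.15976 (2025).

\bibitem{Petrov-15}
{\sc D.~S. Petrov}, {\em Quantum mechanical stabilization of a collapsing Bose-Bose mixture}, Phys. Rev. Lett., 115 (2015), p.~155302.

\bibitem{ReiTri-26}
{\sc L.~Reichmann and A.~Triay}, {\em On the spherical symmetry and finite-range assumptions of the interaction potential in the low energy study of dilute Bose gases}, arXiv:2607.00859 (2026).

\bibitem{Schmitt-16}
{\sc M.~Schmitt, M.~Wenzel, F.~B\"ottcher, I.~Ferrier-Barbut, and T.~Pfau}, {\em Self-bound droplets of a dilute magnetic quantum liquid}, Nature, 539 (2016), pp.~259--262.

\bibitem{Schutzhold-06}
{\sc R.~Sch\"utzhold, M.~Uhlmann, Y.~Xu, and U.~R. Fischer}, {\em Mean-field expansion in Bose-Einstein condensates with finite-range interactions}, Int. J. Mod. Phys. B, 20 (2006), pp.~3555--3565.

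\bibitem{Tri-18}
{\sc A.~Triay}, {\em Derivation of the dipolar Gross-Pitaevskii energy}, SIAM J. Math. Anal., 50 (2018), pp.~33--63.

\bibitem{Tri-19}
{\sc A.~Triay}, {\em Derivation of the time-dependent Gross-Pitaevskii equation for dipolar gases}, arXiv:1904.04000 (2019).

\bibitem{Tri-19b}
{\sc A.~Triay}, {\em Existence of minimizers in generalized Gross-Pitaevskii theory with the Lee-Huang-Yang correction}, arXiv:1904.10672 (2019).

\bibitem{WacSan-16}
{\sc F.~W\"achtler and L.~Santos}, {\em Quantum filaments in dipolar Bose-Einstein condensates}, Phys. Rev. A, 93 (2016), p.~061603.

\bibitem{YauYin-09}
{\sc H.-T. Yau and J.~Yin}, {\em The second order upper bound for the ground energy of a Bose gas}, J. Stat. Phys., 136 (2009), pp.~453--503.

\bibitem{YiYou-00}
{\sc S.~Yi and L.~You}, {\em Trapped atomic condensates with anisotropic interactions}, Phys. Rev. A, 61 (2000), p.~041604.

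\bibitem{Yin-10}
{\sc J.~Yin}, {\em The ground state energy of dilute Bose gas in potentials with positive scattering length}, Comm. Math. Phys., 295 (2010), pp.~1--27.

\end{thebibliography}
\end{document}
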